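# Large deviations for sample covariance matrices, from finite-variance to bounded entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Groux proved a large deviation principle (LDP) for the spectral measure of real sample covariance matrices whose entries have tails $e^{-at^\alpha}$, $0<\alpha<2$. We go beyond both ends of this range. For symmetric light-tailed entries, including random signs and densities proportional to $e^{-a|x|^\alpha}$ with $\alpha\ge2$, we prove a local LDP at speed $n^2$ with an explicit rate function. For heavy tails we prove a full LDP that contains Groux's theorem and also covers power-law, log-normal and almost Gaussian tails.

## 1. Results

Let $X$ be an $n\times p$ matrix of independent copies of $\xi$, where $\mathbb E|\xi-\mathbb E\xi|^2=1$ and $n/p\to c\in(0,\infty)$. Write $L(M)$ for the empirical spectral measure of $MM^*$, and set
$$\mu_n=L(X/\sqrt p),\qquad N=np,\qquad \mu(f)=\int f\,d\mu,\qquad m(\mu)=\int x\,d\mu .$$
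The Marchenko–Pastur law is $\mu_{\rm MP}$. We write $|\cdot|$ for Euclidean and Frobenius norms, $\|\cdot\|$ for the operator norm, and $d$ for a metric of weak convergence.

### 1.1 Previous results

* **Gaussian entries.** For real standard Gaussian $\xi$ and $n\le p$, Hiai and Petz [HP], following [BG], proved the LDP for $\mu_n$ at speed $N$. Its good rate function is
$$I_G(\mu)=\frac12\int\big(x-(1-c)\log x\big)d\mu-\frac c2\iint\log|x-y|\,d\mu\, d\mu-\text{const},$$
with $I_G(\mu_{\rm MP})=0$.
* **Stretched exponential tails.** Groux [G], following Bordenave and Caputo [BC], proved the LDP at speed $n^{1+\alpha/2}$. He assumes that $\xi$ is real, that $-\log\mathbb P(|\xi|>t)\sim at^\alpha$ with $0<\alpha<2$, and that sign and modulus are independent in the tail. Augeri [A1] gave another approach for exact densities in the Wigner case.
* **Other models.** LDPs are known for sparse Wigner matrices [A2] and for Lévy matrices, which have infinite variance [BGM].

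For dense non-Gaussian matrices with light tails, the best results I know are concentration bounds at speed $n^2$ [GZ]. These do not identify a rate. See the introductions of [A2] and [H] for the status of this problem.

### 1.2 Light tails

Here we take $n\le p$; otherwise transpose $X$. We assume:

**(L)** $\xi$ is real and symmetric. Either it is bounded, or it has a density within a constant factor of $e^{-V}$, where $V$ is even and $V-\kappa x^2$ is convex for some $\kappa>0$.

Let $\ell(\tau)=\log\mathbb Ee^{\tau\xi^2}$, with Legendre transform $\ell^*$. Let $\mu/v$ be the image of $\mu$ under $x\mapsto x/v$. For $m=m(\mu)\in(0,\infty)$ define
$$I(\mu)=I_G(\mu/m)+\ell^*(m)=I_G(\mu)-\tfrac12(m-1-\log m)+\ell^*(m),$$
and put $I(\mu)=\infty$ otherwise.

Let $\mathcal F$ be the space of functions $f$ on $[0,\infty)$ with
$$f(s^2)=f(0)+\int_0^\infty(1-\cos us)\hat f(u)\,du,\qquad \|f\|_*:=\int_0^\infty|\hat f(u)|\,u^2(1+u)^4du<\infty .$$
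It contains $C_c^\infty([0,\infty))$. It also contains $\log(1+x/y)$ for $y>0$, with $\hat f(u)=2e^{-u\sqrt y}/u$. Every $f\in\mathcal F$ satisfies $|f'|\le\|f\|_*/2$ and $f(x)=o(x)$ at infinity.

**Theorem A.** Under (L) there is $\varepsilon>0$, depending only on the law of $\xi$, such that the following hold.

**(a)** If $f\in\mathcal F$ and $\|f\|_*<\varepsilon$, then
$$\lim_n\frac1N\log\mathbb E e^{N\mu_n(f)}=\Lambda(f):=\max_\mu\{\mu(f)-I(\mu)\},$$
and the maximizer $\mu_f$ is unique.

**(b)** For these $f$,
$$\lim_{\delta\downarrow0}\liminf_n\frac1N\log\mathbb P\big(d(\mu_n,\mu_f)<\delta\big)=-I(\mu_f),$$
and the same holds with $\limsup$.

**(c)** Let $\mathbf f=(f_1,\dots,f_k)\in\mathcal F^k$, with no smallness condition. Suppose $1,x,f_1,\dots,f_k$ are linearly independent on the support of $\mu_{\rm MP}$. Put $J(y)=\inf\{I(\mu):\mu(\mathbf f)=y\}$. There is a neighbourhood $U$ of $\mu_{\rm MP}(\mathbf f)$, independent of $n$, on which $J$ is finite and such that, for all Borel $B\subset U$,
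$$-\inf_{B^\circ}J\le\liminf\frac1N\log\mathbb P(\mu_n(\mathbf f)\in B)\le\limsup\frac1N\log\mathbb P(\mu_n(\mathbf f)\in B)\le-\inf_{\overline B}J .$$

Thus the entry law matters only through the Cramér rate of $\xi^2$. For random signs, $I=I_G$ on $\{m=1\}$ and $I=\infty$ elsewhere.

Theorem A is local, and I do not prove a global LDP at speed $N$. In fact $I$ cannot be the global rate function in general. For signs, $I\ge I_G$ and $I_G(\delta_0)=\infty$, yet the all-ones matrix has probability $2^{-N}$ and its spectral measure tends to $\delta_0$.

### 1.3 Heavy tails

Now $\xi$ may be complex and uncentred, and $c$ is arbitrary. Put
$$w(t)=-\log\big(t^2\,\mathbb P(|\xi|>t)\big).$$
Finite variance gives $w(t)\to\infty$. We assume:

**(H)** $w$ is regularly varying of index $\alpha\in[0,2]$. If $\alpha=2$, then $w(t)/t^2$ is asymptotic to a function decreasing to $0$. If $\alpha=0$, then
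$$\limsup_{t\to\infty}\frac{\mathbb P(|\xi|>\lambda t)}{\mathbb P(|\xi|>t)}<1\quad\text{for all }\lambda>1.\tag{1}$$

Condition (1) is automatic when $\alpha>0$.

Let $\mathcal D=\{\nu\in\mathcal P([0,\infty]):\nu(\{0\})\ge1-1/c\}$. Let $T\nu=(\sqrt\nu\boxplus_c\sqrt{\mu_{\rm MP}})^2$ be the rectangular free convolution, as in [G]. Lemma 7 extends $T$ continuously to $\mathcal D$. We read $x^0$ as $1_{x>0}$.

**Theorem B.** Under (H), $\mu_n$ satisfies the LDP in $\mathcal P([0,\infty])$ with speed $n\,w(\sqrt p)$ and rate function
$$J_\alpha(\mu)=\inf\Big\{\int x^{\alpha/2}d\nu:\ \nu\in\mathcal D,\ T\nu=\mu\Big\}.$$
If $\alpha>0$, the LDP also holds in $\mathcal P([0,\infty))$, with good rate function.

The case $w(t)\sim at^\alpha$, $0<\alpha<2$, is Groux's theorem, now for complex entries and with no angular assumption. New regimes include:

| Tail of $\xi$ | Speed | Cost of $\nu$ |
|---|---|---|
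| $t^{-\beta}$, $\beta>2$ | $(\beta/2-1)\,n\log n$ | $1-\nu(\{0\})$ |
| log-normal | $\text{const}\cdot n\log^2n$ | $1-\nu(\{0\})$ |
| $e^{-t^2/\log t}$ | $2np/\log p$ | $m(\nu)$ |

Sections 2–4 prove Theorem A. The main step shows that a spectral tilt changes the law of a single entry only by a factor $e^{\vartheta x^2}$. The free energy at fixed variance is then asymptotically constant along a path from $\xi$ to a Gaussian. Section 5 proves Theorem B.

## 2. A Poincaré inequality for the tilted matrix

Fix $K\ge1$. Let $\mathcal A_K$ consist of the symmetric laws of the following two types:

1. laws supported in $[-K,K]$;
2. laws with density between $K^{-1}e^{-V}$ and $Ke^{-V}$, where $e^{-V}$ is an even probability density and $V-x^2/(2K)$ is convex (the value $+\infty$ is allowed).

The integrals $\int e^{x^2/(4K)}d\rho$ are bounded over $\rho\in\mathcal A_K$.

Fix $0<\eta\le1/(100K)$. Unless stated otherwise, in Sections 2–4 we take $\rho\in\mathcal A_K$, $|\theta|\le2\eta$ and $\|f\|_*<\varepsilon$, where $\varepsilon\le\eta$ is small in terms of $K$ and $\eta$. Set $F(X)=N\mu_n(f)$ and
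$$P_n(\rho,f,\theta)=\frac1N\log\int e^{F+\theta|X|^2}d\rho^{\otimes N},\qquad Q\propto e^{F+\theta|X|^2}\rho^{\otimes N}.$$
Write $\rho^\tau$ for the probability measure proportional to $e^{\tau x^2}\rho$.

Entries are indexed by the edges $e$ of the complete bipartite graph on $n+p$ vertices. Put $b=2K$ and
$$A_{ee'}=\partial_e\partial_{e'}F,\qquad B_{ee'}=\partial_e^2\partial_{e'}F .$$
For $e\ne e'$, let $D_{ee'}$ be the supremum of $|\partial_e^j\partial_{e'}^{4-j}F|$ over $j=1,2,3$ and over shifts of $X_e,X_{e'}$ by at most $b$. Put $D_{ee}=0$. In this section, constants $C$ depend only on $K$.

**Lemma 1.** For all $f\in\mathcal F$ and all $X$,
$$\|A\|+\|B\|+\max_e\sum_{e'}D_{ee'}\le C\|f\|_* .$$

*Proof.* Let $\mathcal H(M)=\begin{pmatrix}0&M\\M^*&0\end{pmatrix}$, $H=\mathcal H(X)/\sqrt p$ and $E_e=\mathcal H(1_e)$. Then
$$F=Nf(0)+\frac p2\int\hat f(u)\operatorname{Tr}(1-\cos uH)\,du .$$
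By Duhamel's formula, $\partial_{e_1}\cdots\partial_{e_k}\operatorname{Tr}e^{iuH}$ is $(iu/\sqrt p)^k$ times an average of
$$\operatorname{Tr}(E_{e_{\sigma(1)}}U_1\cdots E_{e_{\sigma(k)}}U_k),\qquad U_j=e^{iut_jH}.$$
The average is over permutations $\sigma$ and $t_j\in[0,1]$, with a law that does not depend on the edges. Each $U_j$ is unitary and symmetric.

For $A$, use $|\operatorname{Tr}(\mathcal H(V)U_1\mathcal H(W)U_2)|\le2|V||W|$.

For $B$ applied to a vector $W$, put $M=U_2\mathcal H(W)U_3$. Then $|\operatorname{Tr}(E_eU_1E_eM)|\le\sum_{a,a'\in e}|M_{aa'}|$. Every vertex lies in at most $p$ edges, so the squares of these bounds sum over $e$ to at most $4p|M|^2=8p|W|^2$. The prefactor $p\cdot p^{-3/2}$ gives the claim.

For $D$, expand the trace into entries. A cyclic word containing both $e$ and $e'$ passes between them at least twice. So each product contains two factors $U_j(a,a')$ with $a\in e$, $a'\in e'$, and its other factors have modulus at most $1$. The shifts change $U_j$ by at most $2bu/\sqrt p$ in norm. Hence
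$$D_{ee'}\le\frac Cp\int|\hat f(u)|\,u^4\Big(\operatorname{avg}\sum_{j}\sum_{a\in e,\,a'\in e'}|U_j(a,a')|^2+\frac{u^2}p\Big)du .$$
By unitarity, the bracket sums over $e'$ to at most $Cp(1+u^2)$. ∎

**Lemma 2.** The measure $Q$, and every measure obtained from it by freezing some entries at arbitrary real values, satisfies
$$\operatorname{Var}g\le C\,\mathbb E\sum_e\sup_{|t|\le b}|\partial_eg(X+t1_e)|^2 .\tag{P}$$
The sum is over the free entries. The function $g$ may be vector-valued; it is $C^1$, with $g$ and $\nabla g$ of polynomial growth.

*Proof for type 1.* We use the discrete Bochner method of [BCDP]. First let $g$ be real-valued. Let $\pi_e$ be the conditional law of $X_e$ given the other entries. Let $\nabla_e^sg$ be the change in $g$ when $X_e$ is replaced by $s$. Put
$$\Pi_eg=-\int\nabla_e^sg\,\pi_e(ds),\qquad\Gamma_e^2=\int(\nabla_e^sg)^2\pi_e(ds).$$
Then $\Pi_e$ is an orthogonal projection in $L^2$, and $\mathbb E\Gamma_e^2=2\mathbb E(\Pi_eg)^2$.

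Fix $e\neq e'$. Use subscripts $00,10,01,11$ for evaluation at $(X_e,X_{e'})$, $(s,X_{e'})$, $(X_e,t)$, $(s,t)$. Define $\Phi(s,t)=F_{11}-F_{10}-F_{01}+F_{00}$ and
$$\omega=e^{3\Phi(s,t)/4}\Big(\int e^{\Phi(s',t)}\pi_e(ds')\int e^{\Phi(s,t')}\pi_{e'}(dt')\Big)^{-1/2}.$$
Let $q$ be the density of our measure with respect to the product of the $\rho$'s. Let $Z_e(\cdot)$ be its $\rho$-integral over entry $e$, as a function of entry $e'$, and define $Z_{e'}$ likewise. Substitution shows that $\omega\,Q(dX)\pi_e(ds)\pi_{e'}(dt)$ has density
$$(q_{00}q_{10}q_{01}q_{11})^{3/4}\big(Z_e(X_{e'})Z_e(t)Z_{e'}(X_e)Z_{e'}(s)\big)^{-1/2}.$$
This is invariant under $X_e\leftrightarrow s$ and under $X_{e'}\leftrightarrow t$. Averaging $\nabla_e^sg\,\nabla_{e'}^tg$ over these symmetries gives $\frac14(g_{11}-g_{10}-g_{01}+g_{00})^2\ge0$. Therefore
$$\mathbb E[\Pi_eg\,\Pi_{e'}g]\ge-\mathbb E\iint\nabla_e^sg\,\nabla_{e'}^tg\,(\omega-1)\,\pi_e(ds)\pi_{e'}(dt).\tag{2}$$

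With $\sigma=s-X_e$ and $\sigma'=t-X_{e'}$, Taylor's formula gives
$$\Phi=A_{ee'}\sigma\sigma'+\tfrac12B_{ee'}\sigma^2\sigma'+\tfrac12B_{e'e}\sigma\sigma'^2+O(D_{ee'}).$$
In particular $\Phi=O(\varepsilon)$, so
$$\omega-1=\tfrac34\Phi-\tfrac12\int\Phi\,d\pi_e-\tfrac12\int\Phi\,d\pi_{e'}+O(\sup\Phi^2).$$

Insert these expansions in (2) and sum over $e\ne e'$, with $X$ fixed. The polynomial terms give a bounded number of sums $\sum_{e\ne e'}M_{ee'}\alpha_e\beta_{e'}$, where $M\in\{A,B,B^T\}$ and $|\alpha_e|,|\beta_e|\le C\Gamma_e$. The remainder is at most
$$C\sum_{e\ne e'}\big(D_{ee'}+A_{ee'}^2+B_{ee'}^2+B_{e'e}^2\big)\Gamma_e\Gamma_{e'} .$$
The symmetric matrix in brackets has row sums $O(\varepsilon)$ by Lemma 1. So both contributions are at most $C\varepsilon\sum\Gamma_e^2$ in modulus.

Thus $\mathcal G=\sum\Pi_e$ satisfies $\mathcal G^2\ge(1-C\varepsilon)\mathcal G\ge\mathcal G/2$. Its kernel consists of the constants, because $q>0$. Hence $\operatorname{Var}g\le\sum\mathbb E\Gamma_e^2$. This inequality extends to vector-valued $g$ by summing over coordinates, and it implies (P).

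*Proof for type 2.* This is the argument of Helffer and Ledoux [Le]. By Gaussian smoothing of $\rho$ and passage to the limit, we may assume the measure has a smooth positive density $e^{-W}$. By the Bakry–Émery and Holley–Stroock criteria, every one-site conditional law has spectral gap at least some $\lambda(K)>0$. For $\mathcal G=\Delta-\nabla W\cdot\nabla$ and $g\in C_c^\infty$, Bochner's formula gives
$$\mathbb E(\mathcal Gg)^2\ge\sum_e\mathbb E\big[(\partial_e^2g)^2+\partial_e^2W\,(\partial_eg)^2\big]-\mathbb E\sum_{e\ne e'}A_{ee'}\partial_eg\,\partial_{e'}g\ge(\lambda-C\varepsilon)\,\mathbb E|\nabla g|^2 .$$
The last step uses the one-site gaps and Lemma 1. So the spectral gap is at least $\lambda/2$, which implies (P). ∎

By the mean value theorem, (P) implies
$$\operatorname{Var}g\le C\Big(\mathbb E|\nabla g|^2+\sum_e\sup|\partial_e^2g|^2\Big).\tag{3}$$
In particular, a centred vector $z$ satisfying (P) obeys
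$$\operatorname{Var}\langle a,z\rangle\le C|a|^2,\qquad\operatorname{Var}(z^TMz)\le C|M|^2\tag{4}$$
for all deterministic vectors $a$ and matrices $M$.

## 3. The law of one entry

**Lemma 3.** Under $Q$, the law of $X_{11}$ is proportional to $e^\psi\rho$, where $\psi$ is even, $\psi(0)=0$ and $|\psi''-2\theta|\le\eta$.

*Proof.* Up to an additive constant, define $\psi(x)$ as the logarithm of the integral of $e^{F+\theta|X|^2}$ over the other entries, with $X_{11}=x$. Flipping the sign of the first row shows that $\psi$ is even. With $e=(1,1)$ frozen at $x$,
$$\psi''=2\theta+\mathbb EA_{ee}+\operatorname{Var}(\partial_eF).$$
By (P) and Taylor's formula, the variance is at most $C\,\mathbb E\sum_{e'}(A_{ee'}^2+B_{e'e}^2+D_{ee'}^2)\le C\varepsilon^2$. Also $|A_{ee}|\le C\varepsilon$. ∎

Next we need a central limit theorem for inner products. For log-concave vectors, a result of this kind was proved by a different method in [JLV].

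**Lemma 4.** Let $r,z$ be independent centred vectors of dimension at most $2p$, both satisfying (P). Let $y=Mz$, where $M$ is deterministic and $\|M\|=O(1)$. Then $\sigma^2:=\mathbb E\langle r,y\rangle^2/p=O(1)$, and
$$\mathbb Ee^{i\langle r,y\rangle/\sqrt p}=e^{-\sigma^2/2}+O(p^{-1/2}).$$

*Proof.* The bounds (4) pass from $z$ to $y$. So the covariances $\Sigma_r,\Sigma_y$ have bounded norm, $\mathbb Ey_j^4\le C$, and $\sigma^2=\operatorname{Tr}(\Sigma_r\Sigma_y)/p=O(1)$. By duality, every complex random variable $\zeta$ satisfies
$$|\mathbb E[y\zeta]|+|\mathbb E[(yy^T-\Sigma_y)\zeta]|\le C\|\zeta\|_{L^2}.\tag{5}$$
For $s\in[0,1]$ put
$$u(r)=\mathbb E_ye^{is\langle r,y\rangle/\sqrt p},\qquad V(r)=\mathbb E_y\big[ye^{is\langle r,y\rangle/\sqrt p}\big],\qquad\chi(s)=\mathbb Eu(r).$$
From (5), uniformly in $r$,
$$|\nabla u|\le\frac C{\sqrt p},\qquad\Big|\nabla V-\frac{is}{\sqrt p}\,u\,\Sigma_y\Big|\le\frac C{\sqrt p},\qquad|\partial_j^2u|+|\partial_j^2V|\le\frac Cp .$$
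By (3), $\mathbb E|u-\chi|^2\le C/p$. Since $|\Sigma_y|^2\le Cp$, the field $W(r)=V(r)-is\chi\Sigma_yr/\sqrt p$ has $\mathbb E|\nabla W|^2\le C/p$. Applying (3) again gives $\operatorname{Var}W\le C/p$.

As $r$ is centred and $\mathbb E|r|^2\le Cp$, we get $|\mathbb E[r^TW]|\le C$. Thus
$$\chi'(s)=\frac i{\sqrt p}\,\mathbb E[r^TV]=-s\sigma^2\chi(s)+O(p^{-1/2}).$$
Integrate from $0$ to $1$. ∎

**Proposition 5.** Fix $\rho$ and a finite sum $f(x)=\sum_k\kappa_k\log(1+x/y_k)$ with $y_k>0$ and $\|f\|_*<\varepsilon$. Let $|\theta_n|\le\eta$. Then every weak limit point of the law of $X_{11}$ under $Q$ equals $\rho^\vartheta$ for some $\vartheta$.

*Proof.* Write
$$X=\begin{pmatrix}x^T&r^T\\Z&X'\end{pmatrix},\qquad x\in\mathbb R^2,\quad Z\in\mathbb R^{(n-1)\times2}.$$

**Step 1.** We claim that for any deterministic sequence of minors $X'$, every subsequence has a further subsequence along which the conditional law of $x$ tends to some $\rho^\vartheta\otimes\rho^\vartheta$.

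Put $Y=X'/\sqrt p$, $G_k=(y_k+YY^T)^{-1}$, and
$$a_k=1+\frac{r^T(y_k+Y^TY)^{-1}r}p,\qquad\mathbf b_k=I_2+\frac{Z^TG_kZ}p,\qquad h_k=\frac{Z^TG_kYr}{\sqrt p}\in\mathbb R^2 .$$
The matrix $\begin{pmatrix}y_kI&-X/\sqrt p\\X^T/\sqrt p&I\end{pmatrix}$ has determinant $\det(y_k+XX^T/p)$. Its Schur complement onto the three distinguished indices is
$$\begin{pmatrix}y_ka_k&-(x-h_k)^T/\sqrt p\\(x-h_k)/\sqrt p&\mathbf b_k\end{pmatrix}.$$
Consequently $F=\text{const}+p\sum\kappa_k\log a_k+p\sum\kappa_k\log\det\mathbf b_k+\Delta$, where
$$\Delta=p\sum_k\kappa_k\log\Big(1+\frac{(x-h_k)^T\mathbf b_k^{-1}(x-h_k)}{p\,y_ka_k}\Big).$$
So the conditional measure is $Q'=\mathcal Z_n^{-1}e^\Delta Q_0$, where $x,r,Z$ are independent under $Q_0$.

Under $Q_0$, the law of $x$ is $\rho^{\theta_n}\otimes\rho^{\theta_n}$. The law of $r$ is obtained from $Q'$ by freezing $x$ and $Z$ at $0$, and similarly for $Z$. Both therefore satisfy (P). Moreover, $Q'$ and $Q_0$ are invariant under a sign flip of the first row, under a sign flip of either distinguished column, and under exchange of these two columns.

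Work under $Q_0$, and pass to a subsequence along which $\theta_n$ and the means and covariances below converge. By (4) and the symmetries, $a_k\to\bar a_k$ and $\mathbf b_k\to\bar b_kI_2$ in probability, for constants $\bar a_k,\bar b_k\ge1$.

Since $\|G_kY\|\le y_k^{-1/2}$, Lemma 4 and the Cramér–Wold device show that $h=(h_{kj})$ converges to a centred Gaussian array $(\mathsf h_{kj})$, independent of $x$. By the symmetries, $(\mathsf h_{k1})_k$ and $(\mathsf h_{k2})_k$ are independent and identically distributed.

On compact sets of $(x,h)$, the variable $\Delta$ is bounded, since $a_k\ge1$ and $\mathbf b_k\ge I_2$. Hence, for continuous compactly supported $\chi$,
$$\mathcal Z_n\,\mathbb E_{Q'}\chi(x,h)\longrightarrow\mathbb E\Big[\chi(x,\mathsf h)\prod_{j=1}^2\exp\sum_k\frac{\kappa_k(x_j-\mathsf h_{kj})^2}{y_k\bar a_k\bar b_k}\Big].\tag{6}$$

Under $Q'$, the vector $(x,h)$ is centred. It has bounded variance by (P), because $\mathbb E(|r|^2+|Z|^2)\le Cp$. So along a further subsequence its law converges to a probability measure. Choosing $\chi\ge0$ equal to $1$ on a large ball in (6) shows that $\mathcal Z_n$ has a limit in $(0,\infty)$. Thus the measure on the right of (6) is finite, and its normalization is the limit law.

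This law is a product over $j$. Write $(\mathsf h_{kj})_k$ as a linear image of a standard Gaussian vector. The exponent is a homogeneous quadratic form in that vector and $x_j$. The Gaussian integral is finite, so completing the square shows that it equals $\text{const}\cdot e^{\vartheta x_j^2}$. This proves the claim.

**Step 2.** Let $g\in C_c^1(\mathbb R)$. By Step 1, $\operatorname{Cov}(g(X_{11}),g(X_{12})\mid X')\to0$ uniformly in $X'$. By exchangeability and (P),
$$\operatorname{Cov}(g(X_{11}),g(X_{12}))\le\operatorname{Var}\Big(\frac1p\sum_jg(X_{1j})\Big)\le\frac{C_g}p .$$
The law of total covariance gives $\operatorname{Var}\mathbb E[g(X_{11})\mid X']\to0$. Using a countable dense family of $g$, any limit point of the law of $X_{11}$ is therefore also a limit of conditional laws along deterministic minors. Step 1 identifies it. ∎

## 4. Proof of Theorem A

### 4.1 Interpolation at fixed variance

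We use two consequences of Chebyshev's association inequality. Reweighting a law by a function nondecreasing in $|x|$ cannot decrease its second moment. If $\rho^\vartheta$ and $\rho$ have the same second moment, then they are equal.

For $\rho$ of variance $v$, define
$$R_n(\rho,f)=\inf_{\theta\in\mathbb R}\{P_n(\rho,f,\theta)-\theta v\}.$$
The function being minimized is convex, with derivative $\mathbb E_QX_{11}^2-v$. By Lemma 3, this derivative is nonnegative at $\eta$ and nonpositive at $-\eta$. So there is a minimizer in $[-\eta,\eta]$, at which $\mathbb E_QX_{11}^2=v$.

The next argument adjusts $\theta$ along the path, in the spirit of adaptive interpolation [BM].

**Proposition 6.** Let $\zeta,\zeta'$ be independent with the same variance $v$, and suppose $\zeta'$ has a density. Suppose the laws $\rho_t$ of $\zeta_t=\zeta\cos t+\zeta'\sin t$, $0\le t\le\pi/2$, all lie in $\mathcal A_K$. Then
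$$R_n(\rho_0,f)-R_n(\rho_{\pi/2},f)\to0 .$$

*Proof.* We may assume $f(0)=0$. The functions $e^{-au}/u$, $a>0$, span a dense subspace of $L^1(u^2(1+u)^4du)$, by Hahn–Banach and uniqueness of Laplace transforms. Also, $|f-\tilde f|\le\delta x$ implies $|R_n(\rho_t,f)-R_n(\rho_t,\tilde f)|\le\delta v$. So we may take $f$ as in Proposition 5.

Differentiating under the expectation and using exchangeability gives
$$\partial_tP_n(\rho_t,f,\theta)=\frac{\mathbb E[\psi'(\zeta_t)\,e^{\psi(\zeta_t)}\,\partial_t\zeta_t]}{\mathbb Ee^{\psi(\zeta_t)}},\tag{7}$$
with $\psi$ from Lemma 3. For $|\theta|\le\eta$ we have $|\psi''|\le3\eta$, so (7) is uniformly bounded. Hence $t\mapsto R_n(\rho_t,f)$ is uniformly Lipschitz. Its derivative is almost everywhere given by (7) at a minimizer $\theta_n(t)$.

Fix $0<t<\pi/2$, and let $\psi_n$ correspond to $\theta_n(t)$. By Arzelà–Ascoli, every subsequence has a further subsequence with $\psi_n\to\psi_\infty$ locally in $C^1$. The law of $X_{11}$ then tends to the normalization of $e^{\psi_\infty}\rho_t$, which has second moment $v$ by dominated convergence. By Proposition 5 this law is some $\rho_t^\vartheta$, so it equals $\rho_t$.

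Thus $\psi_\infty$ is constant on the support of $\rho_t$. That support has no isolated points, since $\rho_t$ has a density. So $\psi_\infty'=0$ there, and (7) tends to $0$. Dominated convergence in $t$ finishes the proof. ∎

### 4.2 The Gaussian endpoint

Let $\gamma_v=\mathcal N(0,v)\in\mathcal A_K$ with $v\le2$. For $\theta<1/(2v)$,
$$P_n(\gamma_v,f,\theta)\to P(\theta):=\max_\mu\{\mu(f)+\theta m(\mu)-I_G(\mu/v)\}.\tag{8}$$
For bounded $f$, absorb $\theta$ into the variance and apply [HP] and Varadhan's lemma. A general $f\in\mathcal F$ is within $\delta x$ of a bounded continuous function, for every $\delta>0$. So (8) follows by comparing with $\theta\pm\delta$. The maximum is attained because maximizing sequences have bounded mean, and $\mu(f)$ is weakly continuous on sets of bounded mean.

On $[-2\eta,2\eta]$, (4) gives $0\le\partial_\theta^2P_n=\operatorname{Var}(|X|^2)/N\le C$. So $P$ is differentiable there. The function $P(\theta)-\theta v$ has a minimizer $\theta_*\in[-\eta,\eta]$, and $P'(\theta_*)=v$. A maximizer in (8) at $\theta_*$ therefore has mean $v$. It follows that
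$$R_n(\gamma_v,f)\to S_f(v):=\sup_{m(\mu)=v}\{\mu(f)-I_G(\mu/v)\},\tag{9}$$
and the supremum is attained. Rescaling $\mu$ to mean $1$ shows that $S_f$ is $\varepsilon$-Lipschitz on $(0,\infty)$.

### 4.3 The free energy

Let $\rho$ be the law of $\xi$, and let $v_\tau=\ell'(\tau)$ be the variance of $\rho^\tau$. Choose a small $\tau_0>0$ with $v_\tau\in[1/2,2]$ for $|\tau|\le\tau_0$.

If $\xi$ is bounded, join $\rho^\tau$ to the centred uniform law of variance $v_\tau$, and join that law to $\gamma_{v_\tau}$, by paths as in Proposition 6. Otherwise join $\rho^\tau$ directly to $\gamma_{v_\tau}$. The uniform law is of both types, and convolution preserves strong log-concavity by the Prékopa–Leindler inequality. So all these paths lie in a single $\mathcal A_K$.

Fix this $K$, then $\eta\le\tau_0$, then $\varepsilon$. Proposition 6 and (9) give $R_n(\rho^\tau,f)\to S_f(v_\tau)$ for $|\tau|\le\eta$.

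Since $\ell^*(v_\tau)=\tau v_\tau-\ell(\tau)$,
$$R_n(\rho^\tau,f)-\ell^*(v_\tau)=\min_{|\theta|\le2\eta}\{P_n(\rho,f,\theta)-\theta v_\tau\}\le P_n(\rho,f,0).\tag{10}$$
At $\theta=0$, Lemma 3 gives $v_{-\eta}\le\mathbb E_QX_{11}^2\le v_\eta$. Equality holds in (10) for a $\tau$ with $v_\tau=\mathbb E_QX_{11}^2$. The middle term of (10) is equicontinuous in $\tau$. Therefore
$$P_n(\rho,f,0)\to\max_{|\tau|\le\eta}\{S_f(v_\tau)-\ell^*(v_\tau)\}.$$
Finally, $\ell^*(v)\ge\ell^*(v_{\pm\eta})\pm\eta(v-v_{\pm\eta})$, and $S_f$ is $\eta$-Lipschitz. So this maximum equals $\max_{v>0}\{S_f(v)-\ell^*(v)\}=\Lambda(f)$. This proves the limit in (a).

### 4.4 Uniqueness and probabilities

Let $g\in\mathcal F$. By Lemma 1, the function $N\mu_n(g)$ has bounded Hessian, and its gradient vanishes at $X=0$. By (3), for $s$ near $0$,
$$0\le\partial_s^2P_n(\rho,f+sg,0)=N\operatorname{Var}\mu_n(g)\le C_g .$$
Hence $s\mapsto\Lambda(f+sg)$ is differentiable at $0$. Every maximizer $\mu$ for $f$ has $\mu(g)$ equal to this derivative. Since $g$ is arbitrary, the maximizer is unique, which completes (a).

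Derivatives of convex functions converge where the limit is differentiable. With the variance bound, this gives
$$\mu_n(g)\to\mu_f(g)\quad\text{in probability under }Q_f\propto e^{N\mu_n(f)}\,\mathbb P.\tag{11}$$
In particular $\mu_n\to\mu_f$ weakly in $Q_f$-probability. For every event $E$,
$$\mathbb P(E)=e^{N\Lambda(f)+o(N)}\,\mathbb E_{Q_f}\big[e^{-N\mu_n(f)}1_E\big].\tag{12}$$

The lower bound in (b) follows from (11) and (12). For the upper bound, discard the event $\{m(\mu_n)>R\}$, whose probability is at most $e^{-N(\eta R-\ell(\eta))}$, with $R$ large. On $\{m\le R\}$ the map $\mu\mapsto\mu(f)$ is continuous, so (12) applies.

For (c), put $y_0=\mu_{\rm MP}(\mathbf f)$. Choose $s_0>0$ with $\|s\cdot\mathbf f\|_*<\varepsilon$ for $|s|\le s_0$. For such $s\ne0$, let $u\neq0$ be the component of $s\cdot\mathbf f$ orthogonal to $1$ and $x$ in $L^2(\mu_{\rm MP})$.

For small $|t|$, the measure $\mu^t=(1+tu)\mu_{\rm MP}$ is a probability measure of mean $1$. So $I(\mu^t)=I_G(\mu^t)$. This is a nonnegative quadratic in $t$ that vanishes at $0$, hence is $O(t^2)$. Meanwhile $\mu^t(s\cdot\mathbf f)=s\cdot y_0+t\mu_{\rm MP}(u^2)$. Thus $\Lambda(s\cdot\mathbf f)>s\cdot y_0$.

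By compactness, there is a closed ball $U$ around $y_0$ such that $\Lambda(s\cdot\mathbf f)-s\cdot y>0$ for $|s|=s_0$ and $y\in U$. This function of $s$ vanishes at $0$, so it has an interior minimizer. At that minimizer, $\mu_{s\cdot\mathbf f}(\mathbf f)=y$, and therefore
$$J(y)=I(\mu_{s\cdot\mathbf f})=s\cdot y-\Lambda(s\cdot\mathbf f).$$
Now (11) and (12) give the small-ball rate $J(y)$ at every $y\in U$. Compactness of $U$ yields (c). ∎

## 5. Proof of Theorem B

We follow the strategy of [BC] and [G] and separate the large entries. A single exponential moment estimate controls all of them.

We use the theorem of Dozier and Silverstein [DS], which needs only i.i.d. entries of variance one. It states that if $M_n$ is deterministic and $L(M_n)\to\nu\in\mathcal P([0,\infty))$, then $L(X/\sqrt p+M_n)\to T\nu$ almost surely.

From now on we work in the compact space $\mathcal P([0,\infty])$. Convergence there is determined by the functions $g_y(x)=1/(y+x)$, for rational $y\ge1$.

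**Lemma 7.** The map $T$ extends continuously to $\mathcal D$. If $L(M_n)\to\nu\in\mathcal D$, then $\mathbb EL(X/\sqrt p+M_n)\to T\nu$.

*Proof.* Let $M^R$ be $M$ with its singular values capped at $R$. Put $Y=X/\sqrt p$ and $G(M)=(i\sqrt y-\mathcal H(M))^{-1}$. Then $\|G(M)-G(M^R)\|\le2/R$, and
$$G(M+Y)-G(M^R+Y)=\big(1+G(M+Y)\mathcal H(Y)\big)\big(G(M)-G(M^R)\big)\big(1+\mathcal H(Y)G(M^R+Y)\big).$$
Take traces and use $\mathbb E|Y|^2=O(n)$. This shows that capping changes $\mathbb EL(Y+M)(g_y)$ by $O(1/R)$, uniformly in $M$.

Apply [DS] to $M_n^R$ and let $R\to\infty$. Then $\mathbb EL(Y+M_n)$ has a limit depending only on $\nu$, which extends $T$. Every $\nu\in\mathcal D$ is a limit of some $L(M_n)$, so a diagonal argument gives continuity. ∎

Put $W=w(\sqrt p)$, so that $1\ll W\ll p$. Choose $K_n\to\infty$ with $K_n^4W/p\to0$. Define
$$S_{ij}=p^{-1/2}X_{ij}1_{|X_{ij}|>K_n},\qquad\nu_n=L(S).$$

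**Step 1: reduction to $\nu_n$.** Form $Z$ from $X$ by replacing each entry of modulus above $K_n$ with an independent sample of $\xi$ conditioned on $|\xi|\le K_n$. Then $Z$ has i.i.d. entries and is independent of $S$. Moreover
$$|X-Z-\sqrt p\,S|^2\le K_n^2\,\#\{(i,j):|X_{ij}|>K_n\}.$$
Since $K_n^2\mathbb P(|\xi|>K_n)\to0$, Hoeffding's inequality shows that this exceeds $\delta N$ with probability at most $e^{-\delta^2N/(2K_n^4)}$, for large $n$.

The function $1/(y+s^2)$ is a difference of two even convex Lipschitz functions of $s$. So $M\mapsto L(M)(g_y)$ is a difference of two convex $Cn^{-1/2}$-Lipschitz functions. As in [GZ], Talagrand's convex concentration inequality gives, uniformly in $M$,
$$\mathbb P\big(|L(Z/\sqrt p+M)(g_y)-\mathbb EL(Z/\sqrt p+M)(g_y)|>\delta\big)\le Ce^{-\delta^2N/(CK_n^2)}.$$
Since $\mathbb E|X-Z|^2=o(N)$, replacing $Z$ by $X$ changes the expectation by $o(1)$, uniformly in $M$.

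Both error probabilities are superexponentially small at speed $nW$. Condition on $S$ and use Lemma 7. For each $\nu\in\mathcal D$ and $\delta>0$, we obtain a neighbourhood $O$ of $\nu$ with
$$\frac1{nW}\log\mathbb P\big(\nu_n\in O,\ d(\mu_n,T\nu)>\delta\big)\to-\infty.\tag{13}$$

We now prove the LDP for $\nu_n$, with rate $\Psi(\nu)=\int x^{\alpha/2}d\nu$ on $\mathcal D$ and $\Psi=\infty$ elsewhere.

**Step 2: upper bound.** Fix $R\ge1$ and $a\in(0,1)$. Let $\varphi(x)=\min(Rx,x^{\alpha/2},R)$. This function is continuous and concave, vanishes at $0$, and is constant on some interval $[b^2,\infty]$. Jensen's inequality and subadditivity give
$$n\nu_n(\varphi)\le\sum_i\varphi\big((SS^*)_{ii}\big)\le\sum_{i,j}\varphi(|S_{ij}|^2).\tag{14}$$
Uniformly for $K_n\le t\le b\sqrt p$,
$$w(t)\ge(1-o(1))\,W\varphi(t^2/p).\tag{15}$$
For $t\ge\delta\sqrt p$, this is the uniform convergence theorem for regularly varying functions. For $t<\delta\sqrt p$ and $\alpha=2$, it follows from (H). For $t<\delta\sqrt p$ and $\alpha<2$, take $\alpha<\alpha'<2$. Potter's bound then gives $w(t)/W\ge\frac12(t/\sqrt p)^{\alpha'}\ge Rt^2/p$, if $\delta$ is small.

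Integration by parts gives
$$\mathbb Ee^{aW\varphi(|S_{11}|^2)}-1\le\frac{2RW}p\Big(K_n^2\,\mathbb P(|\xi|>K_n)+\int_{K_n}^{b\sqrt p}t\,e^{aW\varphi(t^2/p)}\,\mathbb P(|\xi|>t)\,dt\Big).$$
Split the integral at $t_1=\sqrt{p/W}$. The part below $t_1$ is at most $e^R\int_{K_n}^\infty t\,\mathbb P(|\xi|>t)\,dt=o(1)$.

Above $t_1$, use (15) and the fact that $\varphi(x)/x$ is bounded below on $(0,b^2]$. For some $\beta>0$ they give
$$aW\varphi(t^2/p)-w(t)\le-\beta w(t)-\beta(t/t_1)^2 .$$
So this part is at most $\sup_{t\ge t_1}e^{-\beta w(t)}\int_1^\infty e^{-\beta u^2}du/u=o(1)$.

Hence $\mathbb Ee^{aW\varphi(|S_{11}|^2)}=1+o(W/p)$. By (14) and Markov's inequality,
$$\mathbb P(\nu_n(\varphi)\ge s)\le e^{-(as-o(1))nW}.$$
Letting $a\uparrow1$ and $R\to\infty$ gives the small-ball upper bound at each $\nu\in\mathcal D$. A point outside $\mathcal D$ has a neighbourhood that $\nu_n$ eventually avoids, because $\operatorname{rank}S\le p$.

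**Step 3: lower bound.** By moving mass downwards, any $\nu\in\mathcal D$ can be approximated, without increasing $\Psi$, by finitely supported measures on $[0,\infty)$ with mass at $0$ strictly above $1-1/c$. So assume $\nu$ is of this form. The case $\nu=\delta_0$ follows from $\mathbb E|S|^2=o(n)$.

Otherwise choose $k\le\min(n,p)$ and positive atoms $s_1^2,\dots,s_k^2$ of $\nu$ such that
$$\frac1n\sum_i\delta_{s_i^2}+\Big(1-\frac kn\Big)\delta_0\to\nu .$$
Fix $\delta>0$. For an injection $\sigma:[k]\to[p]$, let $E_\sigma$ be the event that
$$s_i<|X_{i\sigma(i)}|/\sqrt p\le(1+\delta)s_i\quad\text{for all }i\le k,$$
and that all other entries have modulus at most $\sqrt p\min_i s_i$.

These events are disjoint, and there are $p!/(p-k)!\ge(p/e)^k$ of them. By (1) and regular variation,
$$\mathbb P(E_\sigma)\ge\big(1-o(1/p)\big)^N\prod_{i\le k}p^{-1}e^{-(s_i^\alpha+o(1))W}.$$
The factors $p^{\pm k}$ cancel. So the union has probability at least $e^{-(\Psi(\nu)+o(1))nW}$.

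Given $E_\sigma$, the selected entries of $S$ form a matrix whose nonzero singular values lie in $[s_i,(1+\delta)s_i]$. The rest of $S$ has expected squared Frobenius norm $o(n)$. Thus, for small $\delta$, the measure $\nu_n$ lies in any prescribed neighbourhood of $\nu$ with conditional probability tending to $1$. This proves the lower bound.

**Step 4: conclusion.** By (13) and Steps 2–3, the pair $(\nu_n,\mu_n)$ has small-ball rate $\Psi(\nu)$ on the graph of $T$, and infinite rate elsewhere. The space is compact, so this is an LDP. Projecting onto $\mu_n$ gives the LDP with rate $J_\alpha$.

If $\alpha>0$, then $J_\alpha$ is infinite outside $\mathcal P([0,\infty))$. So the LDP restricts to that space [DZ, Lemma 4.1.5], with the same compact level sets. ∎

*Remark.* Steps 1–2 use only an upper bound on the tail. Applying them with $w(t)=At^\alpha$ and letting $A\to\infty$ also recovers the degenerate case $a=\infty$ of [G].

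## References

[A1] F. Augeri, *On heavy-tail phenomena in some large deviations problems*, arXiv:1706.06184.

[A2] F. Augeri, *Large deviations of the empirical spectral measure of supercritical sparse Wigner matrices*, arXiv:2401.11925.

[BC] C. Bordenave, P. Caputo, *A large deviation principle for Wigner matrices without Gaussian tails*, Ann. Probab. 42 (2014).

[BCDP] A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta, *Spectral gap estimates for interacting particle systems via a Bochner-type identity*, J. Funct. Anal. 232 (2006).

[BG] G. Ben Arous, A. Guionnet, *Large deviations for Wigner's law and Voiculescu's non-commutative entropy*, Probab. Theory Related Fields 108 (1997).

[BGM] C. Bordenave, A. Guionnet, C. Male, *Large deviations for macroscopic observables of heavy-tailed matrices*, arXiv:2409.14027.

[BM] J. Barbier, N. Macris, *The adaptive interpolation method*, Probab. Theory Related Fields 174 (2019).

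[DS] R. B. Dozier, J. W. Silverstein, *On the empirical distribution of eigenvalues of large dimensional information-plus-noise-type matrices*, J. Multivariate Anal. 98 (2007).

[DZ] A. Dembo, O. Zeitouni, *Large Deviations Techniques and Applications*, 2nd ed., Springer, 1998.

[G] B. Groux, *Asymptotic freeness for rectangular random matrices and large deviations for sample covariance matrices with sub-Gaussian tails*, Electron. J. Probab. 22 (2017), arXiv:1505.05733.

[GZ] A. Guionnet, O. Zeitouni, *Concentration of the spectral measure for large matrices*, Electron. Commun. Probab. 5 (2000).

[H] Y. Han, *Large deviations of the spectral radius of iid subgaussian random matrices*, arXiv:2610.05498.

[HP] F. Hiai, D. Petz, *Eigenvalue density of the Wishart matrix and large deviations*, Infin. Dimens. Anal. Quantum Probab. Relat. Top. 1 (1998).

[JLV] H. Jiang, Y. T. Lee, S. Vempala, *A generalized central limit conjecture for convex bodies*, Geometric Aspects of Functional Analysis, Springer, 2020.

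[Le] M. Ledoux, *Logarithmic Sobolev inequalities for unbounded spin systems revisited*, Séminaire de Probabilités XXXV, Springer, 2001.
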